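\documentclass[reqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\qi}{\mathbf{i}}
\newcommand{\qj}{\mathbf{j}}
\newcommand{\qk}{\mathbf{k}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\title{A topological obstruction to regularity of optimal\\ transport maps on nonnegatively curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
If optimal maps for the squared distance on a closed Riemannian manifold are continuous for all densities bounded away from zero and infinity, then the sectional curvature is nonnegative. We show that continuity restricts the topology strictly more than nonnegative curvature does. In every sufficiently large dimension we construct a closed manifold which admits a nonnegatively curved metric, but on which every Riemannian metric has discontinuous optimal maps. The obstruction depends only on the homotopy type. It disappears on a finite cover, which is a Riemannian quotient of a product of round spheres. The main tool is a unique continuation principle: under the weak Ma--Trudinger--Wang condition, a parallel Jacobi field along an arbitrarily short geodesic segment is tangent to a complete totally geodesic flat. We combine it with a dihedral symmetry which the topology imposes on every nonnegatively curved metric.
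\end{abstract}

\tableofcontents

\section{Introduction}

Let $M$ be a closed Riemannian manifold, and let $\mu,\nu$ be probability measures on $M$ with densities bounded away from zero and infinity. By McCann's theorem \cite{M}, among the maps $T$ which push $\mu$ forward to $\nu$ there is an essentially unique one minimizing
$$
\int_M \dist^2(x,T(x))\,d\mu(x).
$$
Following \cite{FRV1}, we say that $M$ has the \emph{transport continuity property} {\bf (TCP)} if this optimal map is continuous for every such pair $\mu,\nu$.

This property is governed by the curvature condition {\bf (A3w)} of Ma, Trudinger and Wang \cite{MTW,TW}. Loeper \cite{L1} showed that {\bf (A3w)} is necessary for continuity (see \cite{FRV1} for the statement on manifolds), and that it implies nonnegative sectional curvature. Continuity was then proved on round spheres \cite{L2}, on their Riemannian quotients \cite{KM} and perturbations \cite{FR,FRV2}, and on nonfocal manifolds under a strict form of the condition \cite{LV}. Figalli, Kim and McCann \cite{FKM} proved continuity and smoothness on all products of round spheres, where some sectional curvatures vanish. Two recent preprints \cite{O1,O2} show that {\bf (A3w)} implies {\bf (TCP)} on every closed manifold.

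There remains the geometric question of which manifolds satisfy these conditions. Kim \cite{K} found positively curved \emph{metrics} which violate {\bf (A3w)}, but his examples live on spaces which carry other metrics satisfying it. In the opposite direction, Kim and McCann \cite{KM} verified {\bf (A3w)} on the base of every Riemannian submersion from a product of round spheres. To our knowledge, every topological restriction on {\bf (TCP)} found so far is a consequence of nonnegative sectional curvature. This left open whether each nonnegatively curved closed manifold has \emph{some} metric with continuous optimal maps.

Our main result (Theorem~\ref{T:main} and Corollary~\ref{C:discontinuous}) gives a negative answer. In every sufficiently large dimension there is a closed manifold $M$ which admits nonnegative sectional curvature, while no closed Riemannian manifold homotopy equivalent to $M$ satisfies {\bf (A3w)}. A finite cover of $M$ does have a metric with continuous optimal maps.

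The proof starts from the way flat directions occur in the products of spheres of \cite{FKM}: they lie in totally geodesic flat tori. Theorem~\ref{T:flats} shows that this behavior is forced. Under {\bf (A3w)}, if a parallel field of planes tangent to a geodesic has zero curvature along a short segment, then these planes are tangent to a complete totally geodesic flat. Under the stronger condition of nonnegative cross-curvature, a single plane of zero curvature suffices. As a first consequence, the metrics with a product neck constructed by Cheeger \cite{C} and by Grove and Ziller \cite{GZ} on simply connected manifolds all have discontinuous optimal maps. We then find a manifold on which \emph{every} nonnegatively curved metric has a segment of zero curvature planes that is not tangent to a flat.

Several earlier ideas enter. Infinitesimal consequences of {\bf (A3w)} at planes of zero curvature were derived in \cite{FRV1,Le}. For Riemannian quotients of compact Lie groups with bi-invariant metrics, Tapp \cite{T} proved that such planes exponentiate to flats. Verdiani and Ziller \cite{VZ} played forced flatness against analytic continuation to rule out invariant \emph{analytic} metrics on certain cohomogeneity one manifolds. Our strategy resembles theirs, but we assume neither symmetry nor analyticity. The nonnegatively curved metric on $M$ comes from Cheeger's gluing \cite{C}. The splitting theorem of Cheeger and Gromoll was used as a source of topological obstructions in \cite{OW,BK}; here it is used to produce isometries.

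Our examples have infinite fundamental group, and we have not tried to make their dimension small. We do not know whether there are simply connected ones.

\medskip
{\bf Organization of the paper:}
Section~\ref{S:notation} states the curvature conditions in the form we use. Section~\ref{S:prelim} collects facts about group actions and flat manifolds. The unique continuation principle is proved in Section~\ref{S:flats}, for general closed manifolds. Section~\ref{S:main} contains the main theorem, its consequences and an outline of the argument, and Section~\ref{S:proof} gives the proof.

\section{Notation and assumptions}\label{S:notation}

Manifolds and metrics are smooth, and \emph{closed} means compact, connected and without boundary. We write $c=\dist^2/2$. The sectional curvature of the plane $P$ spanned by orthonormal vectors $\xi,\eta$ is $K(P)=\langle R(\xi,\eta)\eta,\xi\rangle$.

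For $v\in T_xM$ in the injectivity domain of $\exp_x$, define a quadratic form on $T_xM$ by
$$
Q_v(\xi):=|\xi|^2-\frac{d^2}{ds^2}\Big|_{s=0}c(\exp_x s\xi,\exp_x v).
$$
It satisfies $Q_v(v)=0$, and as $v\to0$,
\begin{equation}\label{E:Taylor}
Q_v(\xi)=\tfrac13\langle R(\xi,v)v,\xi\rangle+O(|v|^3|\xi|^2).
\end{equation}
Up to a positive constant, the Ma--Trudinger--Wang tensor is $\frac{d^2}{dt^2}\big|_{t=0}Q_{v+t\eta}(\xi)$. Condition {\bf (A3w)} requires it to be nonnegative whenever $\xi\perp\eta$. \emph{Nonnegative cross-curvature} requires the same for all $\xi,\eta$. We only use these conditions for short vectors $v$.

\begin{assumption}[\bf (A3w) near the diagonal]\label{A:MTW}
There is $r>0$, smaller than the injectivity radius, such that for all $x\in M$ and all $v,\xi,\eta\in T_xM$ with $\xi\perp\eta$, the function $t\mapsto Q_{v+t\eta}(\xi)$ is convex on the interval where $|v+t\eta|<r$.
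\end{assumption}

\begin{assumption}[\bf nonnegative cross-curvature near the diagonal]\label{A:NNCC}
The same holds without the restriction $\xi\perp\eta$.
\end{assumption}

By \eqref{E:Taylor}, Assumption~\ref{A:MTW} implies $K\ge0$. The link with optimal maps is the following known result.

\begin{theorem}[\cite{L1}, {\cite[Theorem 1.1]{FRV1}}]\label{T:necessary}
A closed Riemannian manifold with {\bf (TCP)} satisfies {\bf (A3w)}, and hence Assumption~\ref{A:MTW}.
\end{theorem}

When $K\ge0$, the symmetric operator $R(\cdot,\eta)\eta$ is positive semidefinite. Therefore
\begin{equation}\label{E:null}
K(P)=0\quad\Longrightarrow\quad R(\xi,\eta)\eta=0\quad\text{for all }\xi,\eta\in P.
\end{equation}

\begin{lemma}[\bf zeros of $Q$]\label{L:Q}
Suppose $K\ge0$, and let $0<|v|<r$, where $r$ is smaller than the injectivity radius. Then $Q_v\ge0$. If $P$ is a plane containing $v$, and $P_t$ is its parallel transport along $\gamma(t)=\exp_x tv$, then $Q_v$ vanishes on $P$ if and only if $K(P_t)=0$ for all $t\in[0,1]$.
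\end{lemma}
\begin{proof}
By the second variation formula, $|\xi|^2-Q_v(\xi)$ is the minimum of
$$
\int_0^1 |Y'|^2-\langle R(Y,\dot\gamma)\dot\gamma,Y\rangle\,dt
$$
over the fields $Y$ along $\gamma$ with $Y(0)=\xi$ and $Y(1)=0$, and the minimizer is the Jacobi field. Let $E$ be the parallel field with $E(0)=\xi$. Testing with $Y=(1-t)E$ gives
$$
Q_v(\xi)\ge\int_0^1(1-t)^2\langle R(E,\dot\gamma)\dot\gamma,E\rangle\,dt\ge0 .
$$
So $Q_v|_P=0$ implies $K(P_t)\equiv0$. Conversely, if $K(P_t)\equiv0$ and $\xi\in P$, then $(1-t)E$ is a Jacobi field by \eqref{E:null}, and $Q_v(\xi)=0$.
\end{proof}

\section{Preliminary results}\label{S:prelim}

We list the topological tools needed in Section~\ref{S:proof}. Euler characteristic is denoted by $\chi$.

\subsection{Isometries of four-manifolds}

Let $N$ be a closed oriented Riemannian $4$-manifold, and let $g\ne\mathrm{id}$ be an orientation preserving isometry of finite order. The fixed point set $\Fix(g)$ is a disjoint union of finitely many points and closed totally geodesic surfaces.

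\begin{lemma}[\bf fixed point formulas]\label{L:fixed}
In this situation the following hold.
\begin{itemize}
\item[(1)] $\chi(\Fix(g))$ equals the Lefschetz number of $g$.
\item[(2)] If $g^2=\mathrm{id}$, then $\dim H^*(\Fix(g);\Z_2)\le\dim H^*(N;\Z_2)$.
\item[(3)] If $g^2=\mathrm{id}$ and $S$ is the union of the fixed surfaces, then $a\cdot g_*a=a\cdot[S]$ for every $a\in H_2(N;\Z_2)$.
\item[(4)] If $\Fix(g)$ is finite, with rotation angles $\theta_x,\theta'_x$ at $x$, then
$$
\tr(g|H^2_+)-\tr(g|H^2_-)=-\sum_{x\in\Fix(g)}\cot\frac{\theta_x}2\cot\frac{\theta'_x}2 .
$$
\end{itemize}
Moreover, if a prime $p$ does not divide $\chi(N)$, then every finite $p$-group of isometries of $N$ has a fixed point.
\end{lemma}
\begin{proof}
Item (4) is the $G$-signature theorem \cite[Section 6]{AS}. For the rest see \cite[Chapters III and VII]{Br}, and also \cite{E}.
\end{proof}

\begin{lemma}\label{L:alternating}
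Suppose $\chi(N)=4$, and let $G\subset\Isom(N)$ be a subgroup with an abelian subgroup of finite index. Then $G$ does not surject onto the alternating group $A_m$ for any $m\ge25$.
\end{lemma}
\begin{proof}
Suppose it does. The closure $\overline G$ is a compact Lie group whose identity component $\overline G{}^0$ is a torus. The abelian normal subgroup $G\cap\overline G{}^0$ of $G$ has trivial image in the simple group $A_m$. Hence $\overline G/\overline G{}^0=G/(G\cap\overline G{}^0)$ surjects onto $A_m$.

Every compact Lie group has a finite subgroup meeting all its components \cite[Lemme 5.11]{BS}. A Sylow $5$-subgroup of such a subgroup of $\overline G$ surjects onto a Sylow $5$-subgroup of $A_m$, which is not abelian. On the other hand, it has a fixed point by Lemma~\ref{L:fixed}, so it embeds in $O(4)$. A $5$-group in $O(4)$ is abelian, because its irreducible complex representations have degree $1$ or at least $5$. This is a contradiction.
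\end{proof}

\subsection{Flat manifolds}

A \emph{Bieberbach group} is a group of isometries of some $\R^k$ acting freely, properly discontinuously and cocompactly. It has an abelian subgroup of finite index. We use two classical theorems.

\begin{lemma}[\cite{AK}]\label{L:AK}
Every finite group is a quotient of a Bieberbach group.
\end{lemma}

\begin{lemma}[\bf splitting \cite{CG}]\label{L:split}
The universal cover of a closed manifold with $K\ge0$ is isometric to $N\times\R^k$, with $N$ closed and simply connected. Its isometry group is $\Isom(N)\times\Isom(\R^k)$.
\end{lemma}

We also need one explicit flat manifold, a real Bott tower. Let $\Gamma_0$ consist of the maps
\begin{equation}\label{E:Bott}
x\mapsto\diag\big(1,(-1)^{b_1},(-1)^{b_2},(-1)^{b_3}\big)\,x+\tfrac12b,\qquad b\in\Z^4,
\end{equation}
of $\R^4$. This is a group, and $\lambda_a:=b_a\bmod2$ defines homomorphisms $\Gamma_0\to\Z_2$ for $a=1,\dots,4$. Their common kernel is the translation group $\Z^4$, which has index $16$. The action is free: if $a$ is the first index with $b_a$ odd, then \eqref{E:Bott} translates $x_a$ by a half-integer. We regard the $\lambda_a$ as classes in $H^1(\R^4/\Gamma_0;\Z_2)$, and write $\lambda:=\lambda_4$.

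\begin{lemma}\label{L:Bott}
We have $\lambda^4\neq0$ in $H^4(\R^4/\Gamma_0;\Z_2)$.
\end{lemma}
\begin{proof}
Let $L_a$ be the real line bundle with $w_1(L_a)=\lambda_a$. The function $\cos2\pi x_a$ is a section of $L_a$. For $a\ge2$, the function $\sin2\pi x_a$ is a section of $L_a\otimes L_{a-1}$. These two sections have no common zero, so $\lambda_a^2=\lambda_a\lambda_{a-1}$. It follows that $\lambda_4^4=\lambda_4\lambda_3^3=\lambda_4\lambda_3\lambda_2\lambda_1$.

The last class is $w_4(L_1\oplus\dots\oplus L_4)$. The section $(\cos2\pi x_a)_{a=1}^4$ has $16$ zeros on $\R^4/\Z^4$, all transversal. It therefore has exactly one zero on $\R^4/\Gamma_0$, and $w_4\ne0$.
\end{proof}

\section{Unique continuation of flat directions}\label{S:flats}

The results of this section hold on arbitrary closed manifolds. We say that a plane $P\subset T_xM$ \emph{exponentiates to a flat} if $\exp_x:P\to M$ is a totally geodesic isometric immersion.

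\begin{theorem}[\bf continuation to a flat]\label{T:flats}
Let $M$ be a closed Riemannian manifold and $P\subset T_xM$ a plane.
\begin{itemize}
\item[(1)] Suppose Assumption~\ref{A:MTW} holds. If the parallel transport of $P$ has zero curvature along some nontrivial geodesic segment starting at $x$ tangent to $P$, then $P$ exponentiates to a flat.
\item[(2)] Suppose Assumption~\ref{A:NNCC} holds. If $K(P)=0$, then $P$ exponentiates to a flat.
\end{itemize}
\end{theorem}
\begin{proof}
We prove (1) in three steps.

\emph{Step 1: the direction of the segment can be rotated.} For any plane $P\subset T_xM$, put
$$
Z:=\{v\in P:\ 0<|v|<r,\ Q_v|_P=0\}.
$$
We claim that if $v\in Z$, then $Z$ contains every vector of $P$ of length $|v|$.

Let $\xi,\eta$ be an orthonormal basis of $P$ with $v=a\xi+b\eta$ and $a,b>0$. The function $t\mapsto Q_{a\xi+t\eta}(\xi)$ is nonnegative by Lemma~\ref{L:Q}, and convex by Assumption~\ref{A:MTW}. It vanishes at $t=b$ because $v\in Z$, and at $t=0$ because $Q_{a\xi}(a\xi)=0$. Hence it vanishes on $[0,b]$.

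For $0<t\le b$, the semidefinite form $Q_{a\xi+t\eta}$ thus vanishes on the independent vectors $\xi$ and $a\xi+t\eta$, and so on all of $P$. Letting $t\to0$ gives $a\xi\in Z$. In other words, if $O_\theta$ denotes rotation of $P$ by the angle $\theta$, then
$$
v\in Z,\quad|\theta|<\tfrac\pi2\quad\Longrightarrow\quad(\cos\theta)\,O_\theta v\in Z .
$$
Now let $\theta$ be arbitrary. Applying this $m$ times with the angle $\theta/m$ gives $\cos^m(\theta/m)\,O_\theta v\in Z$ for large $m$. Since $\cos^m(\theta/m)\to1$, we get $O_\theta v\in Z$, as claimed.

\emph{Step 2: the segment can be prolonged.} By shortening the given segment, we may assume that its length $\ell$ is less than $r$. Let $w\in P$ be any unit vector, let $\gamma(t)=\exp_xtw$, and let $P_t$ be the parallel transport of $P$ along $\gamma$. By Step 1 and Lemma~\ref{L:Q}, $K(P_t)=0$ for $0\le t\le\ell$.

Suppose that $K(P_t)=0$ on $[a-\ell,a]$. Apply Step 1 to the plane $P_a$ and the vectors $\mp\ell\dot\gamma(a)$. Together with Lemma~\ref{L:Q}, it shows that $K(P_t)=0$ on $[a,a+\ell]$. By induction, $K(P_t)=0$ for all $t\ge0$.

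\emph{Step 3: the resulting surface is a flat.} Let $w(\theta)$ parametrize the unit circle of $P$ by arclength, and put $f(t,\theta)=\exp_xtw(\theta)$. Let $E(t,\theta)$ be the parallel transport of $w'(\theta)$ along $f(\cdot,\theta)$. By Step 2 and \eqref{E:null}, $tE$ is a Jacobi field, so $\partial_\theta f=tE$. The induced metric is therefore $dt^2+t^2d\theta^2$. Using \eqref{E:null} again,
$$
\nabla_t\nabla_\theta E=\nabla_\theta\nabla_tE+t\,R(\partial_tf,E)E=0 .
$$
Since $\nabla_\theta E=-w$ at $t=0$, this gives $\nabla_\theta E=-\partial_tf$. We also have $\nabla_t\partial_tf=\nabla_tE=0$ and $\nabla_\theta\partial_tf=E$. All these fields are tangent to the surface, so its second fundamental form vanishes. This proves (1).

To prove (2), note that for $v,\xi\in P$ with $0<|v|<r$ we can write
$$
Q_v(\xi)=\kappa(v)\det(v,\xi)^2,
$$
where $\kappa\ge0$ is smooth and the determinant is taken in an orthonormal basis of $P$. If $\kappa$ has a zero, then (1) applies by Lemma~\ref{L:Q}. So suppose that $\kappa>0$.

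Let $\eta\in P$ be independent of $v$, and let primes denote derivatives at $v$ in the direction $\eta$. As $\xi$ varies in $P$, the pair $(a,b)=(\det(v,\xi),\det(\eta,\xi))$ takes every value in $\R^2$. Assumption~\ref{A:NNCC} gives $\kappa''a^2+4\kappa'ab+2\kappa b^2\ge0$ for all $a,b$. Hence $2(\kappa')^2\le\kappa\kappa''$, that is, $(1/\kappa)''\le0$. By continuity this also holds for $\eta=v$, so $1/\kappa$ is concave along rays. But \eqref{E:Taylor} and $K(P)=0$ imply that $1/\kappa(v)\to+\infty$ as $v\to0$, which is impossible for a concave function.
\end{proof}

\begin{corollary}\label{C:flats}
Let $M$ be a closed Riemannian $n$-manifold satisfying Assumption~\ref{A:MTW}.
\begin{itemize}
\item[(1)] If a closed surface is isometrically and totally geodesically immersed in $M$, and its curvature vanishes along a nontrivial geodesic segment, then it is flat.
\item[(2)] If an open subset of $M$ is isometric to $\Sigma\times(-\varepsilon,\varepsilon)$, with $\Sigma$ a closed $(n-1)$-manifold, then $\Sigma\times\R$ is a Riemannian covering of $M$.
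\end{itemize}
\end{corollary}
\begin{proof}
In (1), the tangent planes of the surface are parallel along its geodesics, and every point is reached by a geodesic from the initial point of the segment. So the assertion follows from Theorem~\ref{T:flats}(1).

In (2), apply Theorem~\ref{T:flats}(1) to the planes spanned by the normal to $\Sigma$ and a vector tangent to $\Sigma$. It shows that every parallel field along a normal geodesic is a Jacobi field for all time. As $\Sigma$ is totally geodesic, the normal exponential map $\Sigma\times\R\to M$ is a local isometry, and hence a covering.
\end{proof}

By (2) and Theorem~\ref{T:necessary}, a closed manifold with finite fundamental group and a product neck never has {\bf (TCP)}. This applies to the glued metrics of \cite{C,GZ}, but it says nothing about other metrics on the same manifolds. The rest of the paper deals with all metrics at once.

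\section{Nonnegatively curved manifolds without regular metrics}\label{S:main}

\begin{theorem}[\bf topological obstruction]\label{T:main}
For every sufficiently large $n$ there is a closed $n$-manifold $M$ with the following properties.
\begin{itemize}
\item[(1)] $M$ admits a metric of nonnegative sectional curvature.
\item[(2)] $M$ is finitely covered by $(\CP^2\#\overline{\CP}{}^2)\times(\S^1)^{n-4}$.
\item[(3)] No closed Riemannian manifold homotopy equivalent to $M$ satisfies Assumption~\ref{A:MTW}. Thus on every such manifold {\bf (A3w)} fails arbitrarily close to the diagonal.
\end{itemize}
\end{theorem}

We record the consequences for optimal maps before turning to the proof.

\begin{corollary}[\bf discontinuity for every metric]\label{C:discontinuous}
Let $M$ be as in Theorem~\ref{T:main}. For every Riemannian metric on $M$ there are two probability densities, bounded away from zero and infinity, whose optimal map is discontinuous.
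\end{corollary}
\begin{proof}
Combine Theorem~\ref{T:main}(3) with Theorem~\ref{T:necessary}.
\end{proof}

\begin{corollary}[\bf finite covers]\label{C:cover}
A closed manifold may admit nonnegative sectional curvature, and have a finite cover with a metric satisfying {\bf (A3w)}, without itself admitting such a metric.
\end{corollary}
\begin{proof}
We have $\CP^2\#\overline{\CP}{}^2=(\S^3\times\S^2)/\S^1$, where the circle acts by the Hopf action on $\S^3$ and by rotations on $\S^2$. So the cover in Theorem~\ref{T:main}(2) is the base of a Riemannian submersion from a product of round spheres. It satisfies {\bf (A3w)} by \cite{KM}.
\end{proof}

By \cite{O2}, the optimal maps on this cover are homeomorphisms for all densities bounded away from zero and infinity.

\begin{proof}[Sketch of the proof of Theorem~\ref{T:main}]
We let the dihedral group $F$ of order $8$ act on $N=\CP^2\#\overline{\CP}{}^2$, preserving one of Cheeger's nonnegatively curved metrics. The rotation of order four in $F$ fixes a sphere. A closed geodesic $\sigma$ of this sphere lies in two surfaces fixed by reflections in $F$: a Klein bottle and a projective plane.

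Consider any $F$-invariant metric with $K\ge0$. The Klein bottle is flat by the Gauss--Bonnet theorem. The rotation of order four forces the two surfaces to have the same curvature along $\sigma$. So the projective plane has zero curvature along $\sigma$, although it cannot be flat. This violates Corollary~\ref{C:flats}(1). Section~\ref{S:equivariant} shows that the argument needs only a faithful action of $F$ with the right effect on cohomology.

To remove the symmetry assumption we take $M=(N\times\R^k)/\Gamma$, where $\Gamma$ is a Bieberbach group acting on $N$ through $F$. For any metric with $K\ge0$ on $M$, the splitting theorem gives an isometric action of $\Gamma$ on a $4$-manifold homotopy equivalent to $N$. We build into $\Gamma$ a permutation group too large to act on this $4$-manifold. The relations which follow make a suitable subgroup of $\Gamma$ act through $F$. Finally, a characteristic class of degree four shows that this action of $F$ is faithful.
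\end{proof}

\section{Proof of Theorem~\ref{T:main}}\label{S:proof}

\subsection{A dihedral action on $\CP^2\#\overline{\CP}{}^2$}\label{S:model}

Regard $\S^3$ as the unit quaternions. Let $N$ be obtained from $\S^3\times[1,2]$ by collapsing the circles $\{pe^{\qi\theta}\}$ in $\S^3\times\{1\}$ and the circles $\{pe^{\qj\theta}\}$ in $\S^3\times\{2\}$. Then $N$ is the union of two Hopf disc bundles over disjoint spheres $B_1$ and $B_2$.

Conjugation by $(\qi+\qj)/\sqrt2$, combined with the reflection of $[1,2]$, exchanges the two bundles and reverses the orientation of $N$. Hence $N\cong\CP^2\#\overline{\CP}{}^2$. We orient $N$ so that the classes $h_1=[B_1]$, $h_2=[B_2]$, which form a basis of $H_2(N;\Z)$, satisfy
$$
h_1\cdot h_1=1,\qquad h_2\cdot h_2=-1,\qquad h_1\cdot h_2=0 .
$$
We identify $H_2$ with $H^2$ by Poincar\'e duality.

Define two involutions in $SO(4)$ by
$$
\alpha(p)=\qj\,p\,\qj^{-1},\qquad\beta(p)=\qj\,p\,\qk^{-1}.
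$$
Their product $\omega:=\alpha\beta$ is the map $p\mapsto p\,\qi$, and $\iota:=\omega^2$ is the map $p\mapsto-p$. So $\alpha$ and $\beta$ generate a dihedral group $F$ of order $8$ with center $\{1,\iota\}$. Each $g\in F$ satisfies
\begin{equation}\label{E:signs}
g(pe^{\qi\theta})=g(p)e^{\pm\qi\theta},\qquad g(pe^{\qj\theta})=g(p)e^{\pm\qj\theta}.
\end{equation}
The two signs are $(-,+)$ for $\alpha$ and $(-,-)$ for $\beta$. Thus $F$ acts on $N$ preserving orientation, and it acts on $h_1,h_2$ by the same signs:
\begin{equation}\label{E:action}
\alpha_*=\diag(-1,1),\qquad\beta_*=\diag(-1,-1),\qquad\omega_*=\diag(1,-1).
\end{equation}
The involution $\iota$ fixes $B_1$ and $B_2$ pointwise, and acts by $-1$ on their normal bundles.

\begin{lemma}\label{L:Cheeger}
The manifold $N$ has an $F$-invariant metric with $K\ge0$.
\end{lemma}
\begin{proof}
This is Cheeger's construction \cite{C}; we recall it to check the invariance. Multiply the round metric on $\S^3$ by $4/3$ along the circles $\{pe^{\qi\theta}\}$. The curvature operator of this Berger metric has eigenvalues $4/3,4/3,0$. Give the disc $D\subset\mathbb C$ a rotationally symmetric metric with $K\ge0$, which near the boundary is a flat cylinder of radius $2$.

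The quotient of $\S^3\times D$ by the circle action $(p,z)\mapsto(pe^{\qi\theta},e^{-\qi\theta}z)$ is the disc bundle over $B_1$. It has $K\ge0$ by O'Neill's formula. Since $\frac34+\frac14=1$, near its boundary it is the product of the round unit $\S^3$ and an interval. An element $g\in F$ acts isometrically on it by $(p,z)\mapsto(g(p),z)$ or $(g(p),\bar z)$, according to the first sign in \eqref{E:signs}. Near the boundary this action is $g\times\mathrm{id}$.

Repeat the construction with $\qj$ in place of $\qi$, and glue the two pieces.
\end{proof}

\subsection{The obstruction in the presence of symmetry}\label{S:equivariant}

\begin{proposition}\label{P:equivariant}
Let $N'$ be a closed Riemannian $4$-manifold with $K\ge0$, on which $F$ acts faithfully by isometries. Suppose there is an $F$-equivariant ring isomorphism $H^*(N';\Z)\cong H^*(N;\Z)$. Then $N'$ contains a closed totally geodesic surface of positive Euler characteristic whose curvature vanishes along a closed geodesic.
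\end{proposition}
\begin{proof}
We use the isomorphism to orient $N'$ and to regard $h_1,h_2$ as classes on $N'$. The group $F$ preserves the orientation. By \eqref{E:action} and Lemma~\ref{L:fixed}(1),
\begin{equation}\label{E:Euler}
\chi(\Fix(\iota))=4,\qquad\chi(\Fix(\alpha))=2,\qquad\chi(\Fix(\beta))=0 .
\end{equation}
By Lemma~\ref{L:fixed}(2), each of these three fixed sets has total $\Z_2$-Betti number at most $4$.

\emph{Step 1: $\Fix(\iota)$ consists of two spheres.} The two numerical conditions just obtained show that $\Fix(\iota)$ has no first $\Z_2$-homology. So it consists of isolated points and at most two spheres. Let $S$ be the union of the spheres. Since $\iota$ acts trivially on homology, Lemma~\ref{L:fixed}(3) gives $a\cdot[S]=a\cdot a$ for all $a\in H_2(N';\Z_2)$. That is,
\begin{equation}\label{E:char}
[S]\equiv h_1+h_2\pmod2 .
\end{equation}
The map $\omega$ preserves $S$ and acts trivially on homology modulo $2$. If it exchanged two spheres of $S$, we would have $[S]\equiv0$. So it preserves each sphere, and by \eqref{E:action} the integral class of each sphere is a multiple of $h_1$ or of $h_2$. It follows from \eqref{E:char} that there are two spheres $S_1,S_2$, and that $[S_a]$ is an odd multiple of $h_a$. By \eqref{E:Euler} there are no isolated fixed points.

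\emph{Step 2: $\Fix(\omega)=S_1$.} We have $\Fix(\omega)\subset S_1\cup S_2$. On $S_2$ the map $\omega$ reverses orientation. A fixed point there would lie on a one-dimensional component of $\Fix(\omega)$, which is impossible.

On $S_1$ the map $\omega$ preserves orientation, and its square is the identity. If it were not the identity on $S_1$, then $\Fix(\omega)$ would be finite, with one rotation angle equal to $\pi$ at each point. The right-hand side of Lemma~\ref{L:fixed}(4) would then vanish, while the left-hand side equals $2$ by \eqref{E:action}. Hence $\Fix(\omega)=S_1$. Since $\omega^2=\iota$ acts by $-1$ on the normal planes of $S_1$, the map $\omega$ rotates them by a right angle.

\emph{Step 3: a common fixed geodesic.} The involution $\alpha$ normalizes $\langle\omega\rangle$, so it preserves $S_1$. By \eqref{E:action} it reverses the orientation of $S_1$.

It has a fixed point on $S_1$. Otherwise we could lift a generic section of the quotient of the normal bundle over $S_1/\alpha$. The zeros of the lifted section would come in pairs, whereas $[S_1]\cdot[S_1]$ is odd.

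So $\alpha$ fixes a closed geodesic $\sigma\subset S_1$ pointwise, and so does $\beta=\alpha\omega$. Along $\sigma$, each of $\alpha,\beta$ acts as a reflection on the tangent plane of $S_1$. As they preserve the orientation of $N'$, they also act as reflections on the normal plane. Hence the components $\Sigma_\alpha\subset\Fix(\alpha)$ and $\Sigma_\beta\subset\Fix(\beta)$ which contain $\sigma$ are surfaces. Their tangent planes along $\sigma$ are spanned by $\dot\sigma$ and by unit vectors $w_\alpha$, respectively $w_\beta$, normal to $S_1$.

\emph{Step 4: comparison of the two surfaces.} Every component of $\Fix(\alpha)$ or $\Fix(\beta)$ is a point or a surface of nonnegative curvature, so it has $\chi\ge0$. By \eqref{E:Euler} we get $\chi(\Sigma_\beta)=0$, and $\Sigma_\beta$ is flat by the Gauss--Bonnet theorem.

If $\chi(\Sigma_\alpha)$ were $0$, then $\Sigma_\alpha$ would have total $\Z_2$-Betti number $4$. It would then be all of $\Fix(\alpha)$, contrary to \eqref{E:Euler}. So $\chi(\Sigma_\alpha)>0$.

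At each point of $\sigma$, consider the quadratic form
$$
w\mapsto\langle R(w,\dot\sigma)\dot\sigma,w\rangle
$$
on the normal plane of $S_1$. By Step 2 it is invariant under rotation by a right angle, so it is a multiple of $|w|^2$. It vanishes at $w_\beta$, because $\Sigma_\beta$ is flat and totally geodesic. Therefore it vanishes at $w_\alpha$, and $\Sigma_\alpha$ is the required surface.
\end{proof}

Together with Corollary~\ref{C:flats}(1), this already shows that $N$ has no $F$-invariant metric with {\bf (TCP)}.

\subsection{Construction of the manifold}\label{S:construction}

We construct the fundamental group in two stages, starting from the group $\Gamma_0$ in \eqref{E:Bott}.

Let $\Gamma_1=(\Gamma_0\times\Gamma_0)\rtimes\Z$ act on $\R^9=\R^4\times\R^4\times\R$, where the generator $z$ of $\Z$ acts by
$$
z(x,x',y)=(x',x,y+\tfrac12).
$$
This is a Bieberbach group, which contains the translation group $\Z^9$ with index $512$. The involutions $\alpha$ and $\beta\alpha\beta=\alpha\iota$ commute, and conjugation by $\beta$ exchanges them. So the formulas
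$$
\pi(\gamma,\gamma')=\alpha^{\lambda(\gamma)}(\alpha\iota)^{\lambda(\gamma')},\qquad\pi(z)=\beta
$$
define a surjective homomorphism $\pi:\Gamma_1\to F$. Its kernel $\Pi$ contains $\Z^9$ with index $64$, and
\begin{equation}\label{E:center}
\pi(\gamma,\gamma)=\iota^{\lambda(\gamma)}\qquad\text{for }\gamma\in\Gamma_0 .
\end{equation}

Every $\gamma\in\Gamma_1$ has the form $x\mapsto Ax+b$ with $b\in\frac12\Z^9$. Its conjugate by $-\mathrm{id}$ is the map $\bar\gamma:x\mapsto Ax-b$, which lies in $\Z^9\gamma$. Hence $\gamma\mapsto\bar\gamma$ is an automorphism of $\Gamma_1$. It satisfies $\pi(\bar\gamma)=\pi(\gamma)$, and $\bar\gamma=\gamma^{-1}$ for $\gamma\in\Z^9$.

For the second stage put $m=128$ and
$$
\Gamma_2=\{(\gamma_1,\dots,\gamma_m)\in\Gamma_1^m:\ \pi(\gamma_1)=\dots=\pi(\gamma_m)\}.
$$
By Lemma~\ref{L:AK} there is a Bieberbach group $\Delta$, acting on some $\R^l$, with a surjection onto $A_m$. Multiplying $\Delta$ by a lattice, we may take $l$ to be any sufficiently large integer. Let $\Delta$ also act on $(\R^9)^m$ and on $\Gamma_2$, by permuting the $m$ factors through $A_m$. Then
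$$
\Gamma:=\Gamma_2\rtimes\Delta
$$
is a Bieberbach group acting on $\R^k=(\R^9)^m\times\R^l$.

Define $\pi:\Gamma\to F$ to be the common value of the $\pi(\gamma_a)$ on $\Gamma_2$, and to be trivial on $\Delta$. The embedding
$$
\epsilon:\Gamma_1\to\Gamma,\qquad\epsilon(\gamma)=(\gamma,\bar\gamma,\gamma,\bar\gamma,\dots,\gamma,\bar\gamma),
$$
satisfies $\pi\circ\epsilon=\pi$. Finally, let $\Gamma$ act on $N$ through $\pi$, and set
$$
M:=(N\times\R^k)/\Gamma .
$$
This is a closed manifold of dimension $n=4+9m+l$ with fundamental group $\Gamma$. It inherits a metric with $K\ge0$ from Lemma~\ref{L:Cheeger}. The translations in $\ker\pi$ have finite index in $\Gamma$, and the corresponding cover is diffeomorphic to $N\times(\S^1)^k$. This proves parts (1) and (2) of Theorem~\ref{T:main}.

\subsection{Every nonnegatively curved metric has the symmetry}\label{S:forcing}

Let $M'$ be a closed Riemannian manifold with $K\ge0$ which is homotopy equivalent to $M$, and identify $\pi_1(M')$ with $\Gamma$. By Lemma~\ref{L:split} its universal cover is $N'\times\R^{k'}$, and the deck transformations define a homomorphism
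$$
\rho:\Gamma\to\Isom(N').
$$
The homotopy equivalence lifts to the universal covers, and to the covers associated with any subgroup of $\Gamma$. In particular $N'$ is homotopy equivalent to $N$, so it has dimension $4$ and $\chi(N')=4$. Moreover, we obtain a ring isomorphism $H^*(N';\Z)\cong H^*(N;\Z)$ under which $\rho(\gamma)$ acts as $\pi(\gamma)$ for each $\gamma\in\Gamma$.

\begin{lemma}\label{L:factor}
The homomorphism $\rho\circ\epsilon$ is trivial on $\Pi$.
\end{lemma}
\begin{proof}
The image of $\Delta\cap\ker\rho$ in $A_m$ is a normal subgroup. If it were trivial, then $\rho(\Delta)$ would surject onto $A_m$, contrary to Lemma~\ref{L:alternating}. So this image is all of $A_m$.

For $\gamma\in\Pi$, let $\gamma_{(a)}\in\Gamma_2$ have $\gamma$ in position $a$ and the identity elsewhere. By the previous paragraph, $\gamma_{(1)},\dots,\gamma_{(m)}$ are conjugate to each other by elements of $\ker\rho$. Hence $\tau(\gamma):=\rho(\gamma_{(a)})$ does not depend on $a$. Since entries in different positions commute, the homomorphism $\tau$ has abelian image.

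It follows that $\gamma\mapsto\tau(\gamma)\tau(\bar\gamma)$ is a homomorphism on $\Pi$. It is trivial on $\Z^9$, where $\bar\gamma=\gamma^{-1}$. As $\Pi/\Z^9$ has order $64$, we conclude that
$$
\rho(\epsilon(\gamma))=\big(\tau(\gamma)\tau(\bar\gamma)\big)^{64}=1\qquad\text{for all }\gamma\in\Pi .\qedhere
$$
\end{proof}

Thus $\rho\circ\epsilon$ induces an isometric action of $F=\Gamma_1/\Pi$ on $N'$, and the isomorphism $H^*(N';\Z)\cong H^*(N;\Z)$ is $F$-equivariant. Since $\iota$ acts trivially on cohomology, faithfulness needs a separate argument.

\begin{lemma}\label{L:faithful}
This action of $F$ on $N'$ is faithful.
\end{lemma}
\begin{proof}
Every nontrivial normal subgroup of $F$ contains $\iota$, so it suffices to show that $\iota$ acts nontrivially. Throughout the proof, cohomology has coefficients in $\Z_2$. Put
$$
\Lambda=\{\epsilon(\gamma,\gamma):\gamma\in\Gamma_0\}\cong\Gamma_0,\qquad X=\R^k/\Lambda,\qquad Y=(N\times\R^k)/\Lambda .
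$$
The manifold $X$ is homotopy equivalent to $\R^4/\Gamma_0$, so $\lambda^4\ne0$ in $H^4(X)$ by Lemma~\ref{L:Bott}. By \eqref{E:center}, $Y$ is the $N$-bundle over $X$ with monodromy $\iota^\lambda$.

The space $Y$ contains the disjoint submanifolds $Y_a=B_a\times X$, for $a=1,2$. The normal bundle of $Y_a$ is the tensor product of the normal bundle of $B_a$ with the line bundle of class $\lambda$. Its second Stiefel--Whitney class is therefore $u_a+\lambda^2$, where $u_a$ generates $H^2(B_a)$. Let $\hat h_a\in H^2(Y)$ be the class dual to $Y_a$. It restricts to $h_a$ on the fiber, and
\begin{equation}\label{E:restrict}
\hat h_a|_{Y_a}=u_a+\lambda^2,\qquad\hat h_1|_{Y_2}=0,\qquad\hat h_2|_{Y_1}=0 .
\end{equation}

Suppose that $\iota$ acts trivially on $N'$. Then $\rho(\Lambda)$ is trivial, so $Y$ is homotopy equivalent to the product $N'\times(\R^{k'}/\Lambda)$. Pulling back $h_1,h_2$ from $N'$, we find classes $h_1',h_2'\in H^2(Y)$ which restrict to $h_1,h_2$ on the fiber and satisfy
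\begin{equation}\label{E:relations}
h_1'h_2'=0,\qquad(h_1')^2=(h_2')^2 .
\end{equation}
Since $N$ is simply connected, the Serre spectral sequence gives $h_a'=\hat h_a+v_a$ with $v_a\in H^2(X)$.

Restrict the first relation in \eqref{E:relations} to $Y_1$. By \eqref{E:restrict} we obtain $(u_1+\lambda^2+v_1)v_2=0$. The coefficient of $u_1$ in the K\"unneth decomposition shows that $v_2=0$. Restricting to $Y_2$ gives $v_1=0$ in the same way. The second relation, restricted to $Y_1$, now reads $(u_1+\lambda^2)^2=0$. As $u_1^2=0$, this says $\lambda^4=0$, a contradiction.
\end{proof}

\subsection{Final argument}

Suppose that a closed Riemannian manifold $M'$, homotopy equivalent to $M$, satisfies Assumption~\ref{A:MTW}. Then it has $K\ge0$, so Section~\ref{S:forcing} applies. By Lemmas~\ref{L:factor} and~\ref{L:faithful}, the compact factor $N'$ of its universal cover satisfies the hypotheses of Proposition~\ref{P:equivariant}.

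Hence $N'$ contains a closed totally geodesic surface $\Sigma$ with $\chi(\Sigma)>0$ whose curvature vanishes along a closed geodesic. The composition
$$
\Sigma\times\{0\}\subset N'\times\R^{k'}\to M'
$$
is a totally geodesic isometric immersion. By Corollary~\ref{C:flats}(1) the surface $\Sigma$ is flat, which contradicts the Gauss--Bonnet theorem. This proves part (3), and completes the proof of Theorem~\ref{T:main}.\qed

\begin{thebibliography}{FRV2}

\bibitem[AS]{AS} M. F. Atiyah and I. M. Singer, \emph{The index of elliptic operators. III.} Ann. of Math., 87 (1968), 546--604.

\bibitem[AK]{AK} L. Auslander and M. Kuranishi, \emph{On the holonomy group of locally Euclidean spaces.} Ann. of Math., 65 (1957), 411--415.

\bibitem[BK]{BK} I. Belegradek and V. Kapovitch, \emph{Topological obstructions to nonnegative curvature.} Math. Ann., 320 (2001), 167--190.

\bibitem[BS]{BS} A. Borel and J.-P. Serre, \emph{Th\'eor\`emes de finitude en cohomologie galoisienne.} Comment. Math. Helv., 39 (1964), 111--164.

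\bibitem[Br]{Br} G. E. Bredon, \emph{Introduction to Compact Transformation Groups.} Academic Press, 1972.

\bibitem[C]{C} J. Cheeger, \emph{Some examples of manifolds of nonnegative curvature.} J. Differential Geom., 8 (1973), 623--628.

\bibitem[CG]{CG} J. Cheeger and D. Gromoll, \emph{On the structure of complete manifolds of nonnegative curvature.} Ann. of Math., 96 (1972), 413--443.

\bibitem[E]{E} A. L. Edmonds, \emph{Aspects of group actions on four-manifolds.} Topology Appl., 31 (1989), 109--124.

\bibitem[FKM]{FKM} A. Figalli, Y.-H. Kim and R. J. McCann, \emph{Regularity of optimal transport maps on multiple products of spheres.} J. Eur. Math. Soc., 15 (2013), 1131--1166. arXiv:1006.1957.

\bibitem[FR]{FR} A. Figalli and L. Rifford, \emph{Continuity of optimal transport maps and convexity of injectivity domains on small deformations of $\S^2$.} Comm. Pure Appl. Math., 62 (2009), 1670--1706.

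\bibitem[FRV1]{FRV1} A. Figalli, L. Rifford and C. Villani, \emph{Necessary and sufficient conditions for continuity of optimal transport maps on Riemannian manifolds.} Tohoku Math. J., 63 (2011), 855--876.

\bibitem[FRV2]{FRV2} A. Figalli, L. Rifford and C. Villani, \emph{Nearly round spheres look convex.} Amer. J. Math., 134 (2012), 109--139.

\bibitem[GZ]{GZ} K. Grove and W. Ziller, \emph{Curvature and symmetry of Milnor spheres.} Ann. of Math., 152 (2000), 331--367.

\bibitem[K]{K} Y.-H. Kim, \emph{Counterexamples to continuity of optimal transport maps on positively curved Riemannian manifolds.} Int. Math. Res. Not., 2008, Art. ID rnn120.

\bibitem[KM]{KM} Y.-H. Kim and R. J. McCann, \emph{Towards the smoothness of optimal maps on Riemannian submersions and Riemannian products (of round spheres in particular).} J. Reine Angew. Math., 664 (2012), 1--27.

\bibitem[Le]{Le} P. W. Y. Lee, \emph{New computable necessary conditions for the regularity theory of optimal transportation.} SIAM J. Math. Anal., 42 (2010), 3054--3075.

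\bibitem[L1]{L1} G. Loeper, \emph{On the regularity of solutions of optimal transportation problems.} Acta Math., 202 (2009), 241--283.

\bibitem[L2]{L2} G. Loeper, \emph{Regularity of optimal maps on the sphere: the quadratic cost and the reflector antenna.} Arch. Ration. Mech. Anal., 199 (2011), 269--289.

\bibitem[LV]{LV} G. Loeper and C. Villani, \emph{Regularity of optimal transport in curved geometry: the nonfocal case.} Duke Math. J., 151 (2010), 431--485.

\bibitem[MTW]{MTW} X.-N. Ma, N. S. Trudinger and X.-J. Wang, \emph{Regularity of potential functions of the optimal transportation problem.} Arch. Ration. Mech. Anal., 177 (2005), 151--183.

\bibitem[M]{M} R. J. McCann, \emph{Polar factorization of maps on Riemannian manifolds.} Geom. Funct. Anal., 11 (2001), 589--608.

\bibitem[O1]{O1} OpenAI, \emph{Global support and convex injectivity domains under weak MTW.} Preprint, September 2026, {\tt github.com/openai/math}.

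\bibitem[O2]{O2} OpenAI, \emph{Uniform bi-H\"older transport from weak MTW.} Preprint, September 2026, {\tt github.com/openai/math}.

\bibitem[OW]{OW} M. \"Ozaydin and G. Walschap, \emph{Vector bundles with no soul.} Proc. Amer. Math. Soc., 120 (1994), 565--567.

\bibitem[T]{T} K. Tapp, \emph{Flats in Riemannian submersions from Lie groups.} Asian J. Math., 13 (2009), 459--464.

\bibitem[TW]{TW} N. S. Trudinger and X.-J. Wang, \emph{On the second boundary value problem for Monge-Amp\`ere type equations and optimal transportation.} Ann. Sc. Norm. Super. Pisa Cl. Sci. (5), 8 (2009), 143--174.

\bibitem[VZ]{VZ} L. Verdiani and W. Ziller, \emph{Concavity and rigidity in non-negative curvature.} J. Differential Geom., 97 (2014), 349--375.

\end{thebibliography}

\end{document}
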